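# Near-Optimal Degree Bounds for Weighted Stochastic Matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let each edge of a known graph survive independently with probability at least $p$. We show that some subgraph of maximum degree $O(\frac1{p\epsilon}+\frac1{\epsilon^2})$ preserves a $1-\epsilon$ fraction of the expected maximum matching, even with arbitrary edge weights. This improves Behnezhad's strongest bound for unweighted graphs by a factor $1/\epsilon$. We also prove that degree $\epsilon^{-2+o(1)}$ is necessary for every $p\le 1/2$, already in unweighted bipartite graphs. Together with the known lower bound $\Omega(1/(p\epsilon))$, this determines the optimal degree up to a constant factor for $p\le\epsilon$, and up to a factor $\epsilon^{-o(1)}$ for all $p\le1/2$.

## 1. Introduction

Let $G=(V,E)$ be a finite simple graph with edge weights $w_e\ge0$. Write $\mu_w(K)$ for the maximum weight of a matching in a subgraph $K$, and $\mu(K)$ in the unweighted case. For $\pi\in[0,1]^E$, let $G_\pi$ contain each edge $e$ independently with probability $\pi_e$.

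In the stochastic matching problem of Blum et al. [8], we are given survival probabilities $\mathbf p=(p_e)$ with $p_e\ge p>0$. A subgraph $H\subseteq G$ is an *$\epsilon$-sparsifier* if
$$\mathbb E\,\mu_w(H\cap G_{\mathbf p})\ \ge\ (1-\epsilon)\,\mathbb E\,\mu_w(G_{\mathbf p}).$$
The goal is to minimize the maximum degree $\Delta(H)$, which is the number of queries per vertex.

### Previous results

For unweighted graphs, Behnezhad, Derakhshan and Hajiaghayi [5] showed that a degree depending only on $p$ and $\epsilon$ suffices. Azarmehr, Behnezhad, Ghafari and Rubinfeld [2] made it polynomial in $1/p$ for fixed $\epsilon$.

Behnezhad [3] recently obtained the first fully polynomial bound. His main theorem gives degree $O(\log(1/\epsilon)/(p\epsilon^4))$, and his Appendix B outlines an improvement to
$$O\Big(\frac1{p\epsilon^2}+\frac1{\epsilon^3}\Big).$$
He also proves a lower bound [3, Appendix A]: for $p\le 1/2$ and $\epsilon\le1/16$, some unweighted bipartite graph with all $p_e=p$ requires degree $\Omega(1/(p\epsilon))$.

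For weighted graphs, Behnezhad and Derakhshan [4] obtained $\epsilon$-sparsifiers whose degree depends only on $p$ and $\epsilon$, but not polynomially. Derakhshan and Saneian [9] obtained approximation ratio $0.68$ with degree $O(1/p)$.

The very recent preprint [12] also concerns stochastic matching. Its full text was not available to me, so I make no direct comparison with it.

### New results

**Theorem 1.** For every $\epsilon\in(0,1)$, every weighted simple graph with survival probabilities $p_e\ge p$ has an $\epsilon$-sparsifier with
$$\Delta(H)=O\Big(\frac1{p\epsilon}+\frac1{\epsilon^2}\Big).$$
A random $H$ that always obeys this degree bound, and achieves the approximation in expectation, can be sampled in time polynomial in the input size, $1/p$ and $1/\epsilon$.

**Theorem 2.** There are absolute constants $C,\epsilon_0>0$ with the following property. For all $p\in(0,1/2]$ and $\epsilon\le\epsilon_0$, there is an unweighted simple bipartite graph with all $p_e=p$ in which every $\epsilon$-sparsifier has
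$$\Delta(H)\ \ge\ \epsilon^{-2}\exp\big(-C(\log(1/\epsilon))^{2/3}\big).$$

Thus, for small $\epsilon$, the optimal worst-case degree in both the weighted and unweighted problems is
$$\Theta\Big(\frac1{p\epsilon}\Big)\quad\text{if }p\le\epsilon,\qquad\qquad \epsilon^{-2+o(1)}\quad\text{if }\epsilon\le p\le\tfrac12 .$$
In particular, the lower bound of [3] is tight for small $p$ but not for constant $p$. The subpolynomial gap in the second range remains open.

### Ideas

As in [6] and later work, we query some edges outright and sample the others. The analysis in [3] adds all sampled edges at once through a fractional matching. We instead raise their presence probabilities continuously and re-optimize at every moment.

Informally, if both ends of an edge are free with probability $\ell$, then extra presence probability $d\pi$ buys $\ell^2\,d\pi$ of matching probability. Driving $\ell$ down to $\epsilon$ costs about $\int_\epsilon^1\ell^{-2}d\ell\le1/\epsilon$ surviving edges per vertex, or $1/(p\epsilon)$ queries.

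Section 3 makes this precise. Correlations cause a relative loss governed only by the largest probability added to a single edge. The proof uses the covariance argument of [3], integrated over a price per matched edge in order to handle weights.

We can therefore afford to add about $\min\{p,\epsilon\}$ to each sampled edge. Section 4 uses a linear program to choose $O(1/(\epsilon\min\{p,\epsilon\}))$ edges per vertex to query outright, so that this allowance suffices for the rest. Section 5 completes the proof of Theorem 1.

Induced matchings are a standard obstacle to matching sparsification [10]. To use them here, independent edge failures must select one induced matching out of many. Section 6 does this using the $\sqrt n$ fluctuations of $n$-vertex gadgets.

## 2. Achievable vectors

Let $\mathcal P(\pi)$ be the set of vectors $(\Pr[e\in M])_{e\in E}$, where $M\subseteq G_\pi$ is a matching chosen, possibly at random, after seeing $G_\pi$. This set is compact, convex and down-closed in $\mathbb R_{\ge0}^E$. By separation, for $x\ge0$,
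$$x\in\mathcal P(\pi)\iff \langle w,x\rangle\le\mathbb E\,\mu_w(G_\pi)\ \text{ for all }w\in[0,1]^E. \tag{1}$$
Retaining each edge independently with probability $\theta_e\in[0,1]$ shows that
$$x\in\mathcal P(\pi)\ \Longrightarrow\ (\theta_ex_e)_e\in\mathcal P\big((\theta_e\pi_e)_e\big). \tag{2}$$

A subscript $uv$ denotes an undirected edge, and $u\to v$ denotes one of its two orientations. Logarithms are natural unless a base is shown. All hidden constants are absolute.

## 3. Growing an achievable vector

In the next two lemmas, $(W_e)_{e\in E}$ are independent, bounded, nonnegative random weights with no atoms in $(0,\infty)$. Edges of weight $0$ are regarded as absent.

For $c\ge0$, let $M_c$ be the matching of present edges that maximizes $W(M)-c|M|$, with ties broken by a fixed order. For each fixed $c$, almost surely distinct sets of present edges have distinct objective values. Let $X^c_v$ be the indicator that $M_c$ covers $v$.

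The first lemma is the stability and martingale argument of [3], applied to edge weights.

**Lemma 3.** For every $c\ge0$, summing over ordered pairs,
$$\sum_{u,v}|\operatorname{Cov}(X^c_u,X^c_v)|\le16\,\mathbb E|M_c|.$$

*Proof.* Write $X=X^c$. For a vertex $i$, let $M^-$ be the optimal matching among those avoiding $i$. A component of $M_c\triangle M^-$ not containing $i$ could be switched in either matching, and one of the two switches would be a strict improvement. So $M_c\triangle M^-$ is empty if $X_i=0$, and is a single path starting at $i$ otherwise. Accordingly, $V(M_c)$ is $V(M^-)$, or is $V(M^-)\triangle\{i,j\}$ for some $j$.

Number the vertices, assign each edge to one endpoint, and let $B_i$ consist of the weights of the edges assigned to $i$. Let $X^{(i)}$ be the coverage vector after resampling $B_i$. Resampling does not affect $M^-$, so
$$\|X-X^{(i)}\|_1\le2\max\{X_i,X_i^{(i)}\}.$$
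The Doob martingale differences of $X$ are $D_i=\mathbb E[X-X^{(i)}\mid B_1,\dots,B_i]$. They satisfy $\|D_i\|_1\le2$ and $\mathbb E\|D_i\|_1\le4\,\mathbb EX_i$. By orthogonality, $\operatorname{Cov}(X_u,X_v)=\sum_i\mathbb E[D_{i,u}D_{i,v}]$. Hence
$$\sum_{u,v}|\operatorname{Cov}(X_u,X_v)|\le\sum_i\mathbb E\|D_i\|_1^2\le8\sum_i\mathbb EX_i=16\,\mathbb E|M_c|.\qquad\blacksquare$$

Put $\Psi=\mathbb E\mu_W(G)$ and $a_v=\Pr[v\notin V(M_0)]$. For $e=uv$, let
$$R_e=\mu_W(G)-\mu_W(G-u-v)\ge0$$
be the cost of freeing both endpoints. The next lemma bounds the expected gain from inserting an edge of weight $b$.

**Lemma 4.** There are $\kappa_e,h_v\ge0$ with $\sum_e\kappa_e\le16\Psi$ and $\sum_vh_v\le4\Psi$ such that, for every edge $e=uv$ and every $b\ge0$,
$$\mathbb E(b-R_e)_++\kappa_e\ \ge\ \max\{a_ua_vb,\ \ a_v(b-h_u),\ \ a_u(b-h_v)\}.$$

*Proof.* Fix $c>0$. For every component $P$ of $M_0\triangle M_c$, optimality of $M_c$ gives
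$$W(P\cap M_0)-W(P\cap M_c)\le c\,\big(|P\cap M_0|-|P\cap M_c|\big)\le c. \tag{3}$$
We draw two consequences.

First, almost surely $V(M_c)\subseteq V(M_0)$. Otherwise some component is a path starting with an edge of $M_c$. For that path the middle term of (3) is at most $0$, which contradicts the unique optimality of $M_0$. Therefore
$$a_v(c):=\Pr[v\notin V(M_c)]\ge a_v.$$

Second, if $M_c$ misses both $u$ and $v$, then $R_{uv}\le2c$. Indeed, switch $M_0$ along the at most two paths of $M_0\triangle M_c$ that end at $u$ or $v$. The resulting matching misses both vertices, and each switch loses at most $c$ by (3).

Define
$$\kappa_{uv}=2\int_0^\infty|\operatorname{Cov}(X_u^c,X_v^c)|\,dc,\qquad h_u=2\int_0^\infty(1-a_u(c))\,dc .$$
By the second consequence,
$$\mathbb E(b-R_e)_+=2\int_0^{b/2}\Pr[R_e\le2c]\,dc\ \ge\ 2\int_0^{b/2}a_u(c)a_v(c)\,dc-\kappa_e .$$
By the first, the integral term on the right is at least $a_ua_vb$. It is also at least $2a_v\int_0^{b/2}a_u(c)\,dc\ge a_v(b-h_u)$, and symmetrically at least $a_u(b-h_v)$.

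It remains to bound the sums. The function $c\mapsto\max_M(W(M)-c|M|)$ is piecewise linear with slope $-|M_c|$, and it decreases from $\mu_W(G)$ to $0$. Hence $\int_0^\infty\mathbb E|M_c|\,dc=\Psi$, which gives $\sum_vh_v=4\Psi$. Since $G$ is simple, each edge accounts for its own two ordered pairs in Lemma 3. This gives $\sum_e\kappa_e\le16\Psi$. $\blacksquare$

We now come to the main tool. Informally, $\rho_e$ is the rate at which $e$ is offered for use when both endpoints are free. The rate $\beta_{u\to v}$ is for use when $v$ is free, evicting the current partner of $u$ if necessary.

**Lemma 5 (growth lemma).** Let $\pi(t)\in[0,1]^E$ and $x(t)\in\mathbb R^E_{\ge0}$ be Lipschitz on $[t_0,t_1]$. Let $\ell_v,\rho_e,\beta_{u\to v}$ be bounded, measurable, nonnegative functions of $t$. Suppose that for almost every $t$, every vertex $v$ and every edge $e=uv$,
$$\ell_v\le1-\sum_{f\ni v}x_f,$$
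$$\dot\pi_e=\rho_e+\beta_{u\to v}+\beta_{v\to u},\qquad \dot x_e=\rho_e\ell_u\ell_v+\beta_{u\to v}\ell_v+\beta_{v\to u}\ell_u .$$
Put
$$\lambda(t)=16\max_e\dot\pi_e+4\max_u\sum_v\beta_{u\to v}\ell_v .$$
If $x(t_0)\in\mathcal P(\pi(t_0))$, then $\exp\big(-\int_{t_0}^{t_1}\lambda\big)\,x(t_1)\in\mathcal P(\pi(t_1))$.

*Proof.* Fix $\eta>0$, and let $\xi_e$ be independent and uniform on $[1,1+\eta]$. For $w\in[0,1]^E$, put $W_e=\xi_ew_e\mathbf 1[e\in G_\pi]$ and $\Psi(\pi,w)=\mathbb E\mu_W(G)$. Lemma 4 applies to these weights. The function $\Psi$ is multilinear in $\pi$ and continuous in $w$, and
$$\mathbb E\mu_w(G_\pi)\le\Psi(\pi,w)\le(1+\eta)\,\mathbb E\mu_w(G_\pi).$$

We need two derivative bounds. The derivative in $\pi_e$ is the expected difference between the optima with $e=uv$ forced present and forced absent. The former optimum is at least $\max\{\mu_W(G),\,w_e+\mu_W(G-u-v)\}$, and the latter is at most $\mu_W(G)$. Thus
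$$\partial\Psi/\partial\pi_e\ge\mathbb E(w_e-R_e)_+. \tag{4}$$
If $w_e>0$, almost sure uniqueness of $M_0$ and dominated convergence give
$$\partial\Psi/\partial w_e=\mathbb E\big[\xi_e\mathbf 1[e\in M_0]\big]\ge\Pr[e\in M_0]. \tag{5}$$

Let $\alpha(t)=\exp(-\int_{t_0}^t\lambda)\le1$, and define
$$\varphi(t,w)=\Psi(\pi(t),w)-\alpha(t)\langle w,x(t)\rangle,\qquad \varphi_*(t)=\min_{w\in[0,1]^E}\varphi(t,w).$$
The function $\varphi_*$ is Lipschitz. We have $\varphi_*(t)\le\varphi(t,0)=0$, and $\varphi_*(t_0)=0$ by (1). We claim that $\varphi_*'\ge0$ almost everywhere.

Take an interior $t$ at which the hypotheses hold, $\varphi_*$ is differentiable and $\dot\alpha=-\lambda\alpha$. Let $w$ be a minimizer at $t$. The function $\varphi(\cdot,w)-\varphi_*$ is nonnegative and vanishes at $t$, so $\varphi_*'(t)=\partial_t\varphi(t,w)$.

If $w_e>0$, minimality gives $\partial\varphi/\partial w_e\le0$, so $\Pr[e\in M_0]\le\alpha x_e\le x_e$ by (5). If $w_e=0$, then $e$ is never in $M_0$. Consequently $a_v\ge\ell_v$ for every $v$.

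The left side of the inequality in Lemma 4 is nonnegative, so that inequality remains true with $\ell$ in place of $a$. Apply it with $b=w_e$. Weight its three bounds by $\rho_e$, $\beta_{u\to v}$ and $\beta_{v\to u}$, and use (4):
$$\begin{aligned}\sum_e\dot\pi_e\frac{\partial\Psi}{\partial\pi_e}
&\ge\langle w,\dot x\rangle-\sum_e\dot\pi_e\kappa_e-\sum_uh_u\sum_v\beta_{u\to v}\ell_v\\
&\ge\langle w,\dot x\rangle-\lambda\Psi .\end{aligned}$$
Therefore
$$\varphi_*'(t)\ge(1-\alpha)\langle w,\dot x\rangle+\lambda\big(\alpha\langle w,x\rangle-\Psi\big)=(1-\alpha)\langle w,\dot x\rangle-\lambda\varphi_*(t)\ge0 .$$
Hence $\varphi_*(t_1)=0$. Letting $\eta\to0$ and applying (1) finishes the proof. $\blacksquare$

## 4. Choosing which edges to sample

Edges queried outright will be matched first. They use up free probability, which slows the insertion of the sampled edges. The two classes must therefore be chosen together.

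The next lemma does this. It describes the insertion in reverse time, with $z_e(t)$ the mass of $e$ still to be inserted. The numbers $g_{u\to v}$ are masses postponed to the very end, to keep $v$ free in the meantime.

**Lemma 6.** Let $0<\delta<1$ and $m\ge1$. Let $E_1\subseteq E$ carry numbers $0<q_e\le1/m$. There are a set $N\subseteq E_1$, an orientation of $N$, numbers $\sigma_v\ge\delta$, and numbers $g_{u\to v}\ge0$ for both orientations of each edge of $E_1$, such that the following hold.

**(a)** Every vertex is incident to at most $m$ edges of $E_1\setminus N$.

**(b)** We have
$$g_{u\to v}\le2q_{uv},\qquad \sum_vg_{u\to v}\le\frac\delta2,\qquad \sigma_v\le2\Big(\delta+\sum_ug_{u\to v}\Big).$$

**(c)** For $e\in N$ oriented $u\to v$, put $z_e(t)=\min\{q_e,\ t\sigma_v/m\}$. For each vertex $v$, put $Z_v(t)=\sum_{e\in N,\,e\ni v}z_e(t)$. If $e\in N$ is oriented $u\to v$, and $t\ge1$ satisfies $z_e(t)<q_e$, then
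$$Z_u(t)\ge\frac{\delta\,t^{3/4}}{32},\qquad Z_v(t)\ge\frac{\sigma_v\,t^{3/4}}{32}.$$

These objects can be found in polynomial time.

*Proof.* Call both orientations of each edge of $E_1$ *arcs*. Write $q_a$ for the value on the edge underlying an arc $a$. For each vertex $v$ and each level $j=0,\dots,\lfloor\log_{16}(1/\delta)\rfloor$, create two *bins*, $\mathrm{out}(v,j)$ and $\mathrm{in}(v,j)$. An arc $u\to v$ is adjacent to the bins $\mathrm{out}(u,j)$ and $\mathrm{in}(v,j)$ for all $j$.

Introduce a flow variable $f(a,B)$ for every adjacent arc and bin, and set
$$f(a)=\sum_Bf(a,B),\qquad\sigma_v=\delta+\sum_{a\text{ with head }v}f(a).$$
Maximize $\sum_af(a)$ subject to these constraints:

- $0\le f(a,B)\le16^{-j}q_a$ when $B$ has level $j$.
- $f(a)\le\sigma_v/m$ when $a$ has head $v$.
- The total flow into $\mathrm{out}(v,j)$ is at most $2^{-j-2}\delta$.
- The total flow into $\mathrm{in}(v,j)$ is at most $2^{-j-2}\sigma_v$.

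This is a bounded linear program, and $f=0$ is feasible. Fix an optimal solution.

Call an arc $a$ with head $v$ *slack* if $f(a)<\sigma_v/m$. Form the residual digraph on arcs and bins. One may step from an arc $a$ to an adjacent level-$j$ bin $B$ if $f(a,B)<16^{-j}q_a$, and from $B$ to $a$ if $f(a,B)>0$. Call an arc or bin *reachable* if it can be reached from a slack arc in zero or more steps.

Every reachable bin is filled to capacity. Otherwise, push a small amount of flow along a simple residual path from a slack arc to that bin. Among the arc totals and bin totals, only those of the first arc and the last bin change, and both increase. No $\sigma_v$ decreases, so no capacity decreases. The new solution is feasible and better, a contradiction.

Let $N$ consist of the edges having a reachable arc. Orient each such edge along a reachable arc. If both arcs are reachable, choose one whose head has the larger $\sigma$.

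*(a)* If $uv\in E_1\setminus N$, then $u\to v$ is not slack, so it carries flow $\sigma_v/m$. The arcs with head $v$ carry less than $\sigma_v$ in total.

*(b)* Let $g_{u\to v}$ be the total flow from the arc $u\to v$ into out-bins. The first two bounds follow from $\sum_j16^{-j}\le2$ and $\sum_j2^{-j-2}\le1/2$. The in-bins of $v$ receive at most $\sigma_v/2$ in total, so $\sigma_v\le\delta+\sum_ug_{u\to v}+\sigma_v/2$. This is the third bound.

*(c)* Let $a$ be the reachable arc $u\to v$. Since $t\sigma_v/m<q_e\le1/m$, we have $t<1/\delta$. So there is a level $j$ with $16^j\le t<16^{j+1}$. Let $B$ be $\mathrm{out}(u,j)$ or $\mathrm{in}(v,j)$. Then
$$f(a,B)\le\sigma_v/m<16^{-j}q_e,$$
so $B$ is reachable and hence full.

Any arc $a'$ with $f(a',B)>0$ is reachable too, so its edge $e'$ lies in $N$. If $v'$ is the head of $a'$, our choice of orientation gives
$$z_{e'}(t)\ge\min\{q_{e'},\,16^j\sigma_{v'}/m\}\ge16^jf(a',B).$$
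The arcs adjacent to $B$ lie on distinct edges, all incident to the vertex of $B$. Summing over them gives $Z_u(t)\ge8^j\delta/4$ and $Z_v(t)\ge8^j\sigma_v/4$. Finally, $8^j\ge t^{3/4}/8$. $\blacksquare$

## 5. Proof of Theorem 1

For $0<\delta<1$, set
$$\tau=2^{-21}\min\{p,\delta\},\qquad m=\frac1{\delta\tau}=O\Big(\frac1{p\delta}+\frac1{\delta^2}\Big).$$

**Proposition 7.** Let $q\in\mathcal P(\mathbf p)$ satisfy $\sum_{e\ni v}q_e\le1-\delta$ for all $v$. There is $\pi$ with $0\le\pi_e\le p_e$ such that
$$\exp(-17\delta)\,q\in\mathcal P(\pi),\qquad\sum_{e\ni v}\frac{\pi_e}{p_e}\le3m\quad\text{for all }v.$$

*Proof.* Discard the edges with $q_e=0$. Call $e$ *heavy* if $q_e>1/m$. Each vertex has at most $m$ heavy edges. Apply Lemma 6 to the set $E_1$ of non-heavy edges. Put $g=0$ on heavy edges and $z_e\equiv0$ for $e\notin N$. With $T=1/\delta$, we have $z_e(T)=q_e$ for all $e\in N$.

**Postponed mass.** For both orientations of every edge, define
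$$\hat g_{u\to v}=\delta^2\int_0^T\frac{z'_{uv}(t)}{(\delta+Z_u(t))^2}\,dt,\qquad s_v=\sum_u\hat g_{u\to v}.$$
Then $\hat g_{u\to v}\le q_{uv}$ and $\sum_v\hat g_{u\to v}=\delta^2\int_0^TZ_u'/(\delta+Z_u)^2\,dt\le\delta$. Put
$$d_{u\to v}=\frac{g_{u\to v}+\hat g_{u\to v}}{12},\qquad d_{uv}=d_{u\to v}+d_{v\to u}.$$
These vanish on heavy edges. By Lemma 6(b),
$$d_e\le\frac{q_e}2,\qquad\sum_vd_{u\to v}\le\frac\delta8,\qquad\delta+\sum_{e\ni v}d_e\ge\frac{\sigma_v+s_v}{24}. \tag{6}$$

We now describe a trajectory for Lemma 5 in two phases.

**Phase 1.** Here the parameter $t$ decreases from $T$ to $0$ at unit speed. Set
$$x_e(t)=(q_e-d_e)\Big(1-\frac{z_e(t)}{q_e}\Big),\qquad\ell_v(t)=\frac{\sigma_v+s_v+Z_v(t)}{24}.$$
The starting presence probabilities are $\pi^0_e=0$ for $e\in N$ and $\pi_e^0=p_e(1-d_e/q_e)$ otherwise. By (2), $x(T)\in\mathcal P(\pi^0)$.

Since $q_e-x_e(t)\ge d_e+z_e(t)/2$, the bounds (6) give $\ell_v(t)\le1-\sum_{e\ni v}x_e(t)$. The hypotheses of Lemma 5 therefore hold if we take $\beta=0$ and increase $\pi_e$ at the rate
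$$\rho_e(t)=\Big(1-\frac{d_e}{q_e}\Big)\frac{z_e'(t)}{\ell_u(t)\ell_v(t)}\qquad(e=uv).$$
Let $r_e=\int_0^T\rho_e\,dt$ be the total increase. We need two estimates.

For the first, let $e\in N$ be oriented $u\to v$. Then $z_e'=\sigma_v/m$ while $z_e<q_e$, and $z_e'=0$ for larger $t$. For $t\le1$, the bounds $\ell_u\ge\delta/24$ and $\ell_v\ge\sigma_v/24$ give $\rho_e\le576\tau$. For $t\ge1$, Lemma 6(c) gives $\rho_e\le576\cdot1024\,\tau\,t^{-3/2}$ almost everywhere. Hence
$$\int_0^T\max_e\rho_e\,dt\le576\cdot2049\,\tau<0.6\cdot2^{21}\tau. \tag{7}$$

For the second, Cauchy–Schwarz gives, at every vertex $v$,
$$\begin{aligned}
\sum_ur_{uv}&\le576\sum_u\int_0^T\frac{z'_{uv}\,dt}{(\delta+Z_u)(\delta+s_v+Z_v)}\\
&\le576\Big(\sum_u\int_0^T\frac{z'_{uv}\,dt}{(\delta+Z_u)^2}\Big)^{1/2}\Big(\int_0^T\frac{Z_v'\,dt}{(\delta+s_v+Z_v)^2}\Big)^{1/2}\\
&\le576\Big(\frac{s_v}{\delta^2}\cdot\frac1{\delta+s_v}\Big)^{1/2}\le\frac{576}\delta .
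\end{aligned}\tag{8}$$

**Phase 2.** Phase 1 ends at $x=q-d$. Now move $x$ linearly to $q$ in unit time, using
$$\ell_v=\delta,\qquad\rho_e=0,\qquad\beta_{u\to v}=d_{u\to v}/\delta .$$
By (6), $\dot\pi_e=d_e/\delta\le\tau/2$ and $\sum_v\beta_{u\to v}\ell_v\le\delta/8$.

**The final probabilities.** The trajectory ends at $\pi_e=\pi^0_e+r_e+d_e/\delta$. We check that $\pi_e\le p_e$.

- If $e$ is heavy, then $\pi_e=p_e$.
- If $e\in E_1\setminus N$, then $\pi_e=p_e-d_e(p_e/q_e-1/\delta)\le p_e$, because $q_e\le\delta\tau\le\delta p_e$.
- If $e\in N$, then $\pi_e\le2^{21}\tau\le p$ by (7).

The probabilities only increase, so they stay in $[0,1]$ throughout. Over the two phases,
$$\int\lambda\le16\big(0.6\cdot2^{21}\tau+\tau/2\big)+\delta/2\le17\delta .$$
Lemma 5 gives $\exp(-17\delta)\,q\in\mathcal P(\pi)$.

Finally, each vertex has at most $2m$ edges outside $N$. By (8) and $\sum_{e\ni v}d_e\le1$,
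$$\sum_{e\ni v}\frac{\pi_e}{p_e}\le2m+\frac{577}{p\delta}\le3m.\qquad\blacksquare$$

### Sampling the sparsifier

Let $\delta=\epsilon/20$ and $\mathrm{OPT}=\mathbb E\mu_w(G_{\mathbf p})$. Let $q^*_e$ be the probability that a fixed maximum-weight matching algorithm selects $e$ in $G_{\mathbf p}$. Apply Proposition 7 to $q=(1-\delta)q^*$. The resulting $\pi$ satisfies
$$\mathbb E\mu_w(G_\pi)\ge(1-18\delta)\,\mathrm{OPT}.$$

Form $H_0$ by including each edge independently with probability $\pi_e/p_e$. Then $H_0\cap G_{\mathbf p}$ is distributed as $G_\pi$. Obtain $H$ by deleting every edge that has an endpoint of $H_0$-degree greater than $6m+1$. Thus $\Delta(H)\le6m+1$ always.

To bound the loss from this deletion, fix a total order on matchings that refines the order by weight. Let $M$ be the best matching of $H_0\cap G_{\mathbf p}$. Fix an edge $e$ and an endpoint $v$, and let $Y$ count the other edges of $H_0$ at $v$. The mean and variance of $Y$ are at most $3m$. By Chebyshev's inequality, $\Pr[Y>6m]\le1/(3m)\le\delta/2$.

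Condition on everything except the indicators counted by $Y$. The event $\{e\in M\}$ is decreasing in these indicators: if $e\in M$, then no other edge at $v$ is in $M$, and deleting one leaves $M$ unchanged. The event $\{Y>6m\}$ is increasing. Harris's inequality [11] states that an increasing event and a decreasing event are nonpositively correlated under a product measure. So
$$\Pr[e\in M,\ Y>6m]\le(\delta/2)\Pr[e\in M].$$
Considering both endpoints gives $\Pr[e\in M\cap H]\ge(1-\delta)\Pr[e\in M]$. Therefore
$$\mathbb E\mu_w(H\cap G_{\mathbf p})\ge(1-19\delta)\,\mathrm{OPT}.$$
By averaging, some outcome $H$ is an $\epsilon$-sparsifier.

### Running time

Put $\zeta=\delta p/(4|E|)$. By Hoeffding's inequality, polynomially many simulations give empirical frequencies $\bar q$ with $\|\bar q-q^*\|_\infty\le\zeta$, except with probability $\delta/2$. Use $\tilde q_e=(\bar q_e-\zeta)_+$ in place of $q^*_e$. Its vertex sums are always at most $1$, so the construction is always defined.

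When the estimates are accurate, $\tilde q\le q^*$, so $\tilde q\in\mathcal P(\mathbf p)$. Also $\langle w,\tilde q\rangle\ge(1-\delta/2)\mathrm{OPT}$, because $\mathrm{OPT}\ge p\max_ew_e$. The overall ratio is thus at least $1-20\delta=1-\epsilon$.

It remains to solve one linear program and evaluate the integrals. Their integrands have at most $|E|+1$ pieces, each a constant divided by a product of two linear functions. The numbers $\hat g_{u\to v}$ can be computed exactly. It suffices to overestimate each $r_e$ by a factor of at most $3/2$: the constants above leave room for this, and increasing $\pi$ only increases $\mathbb E\mu_w(G_\pi)$. This proves Theorem 1. $\blacksquare$

## 6. Proof of Theorem 2

Notation in this section is independent of Sections 3–5. Let $p\le1/2$, let $\epsilon$ be small, and put $\Lambda=\log(1/\epsilon)$. The construction has an integer parameter $h\ge1$, fixed in Section 6.3. Put $k=2^{h^3}$.

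The graph has three kinds of gadget. *Switches* generate a random state. *Ports* carry a blown-up union of induced matchings, one for each state. *Guards* absorb all ports except those of the matching selected by the state.

### 6.1 Ingredients

**Induced matchings.** We use a product of sphere constructions in the style of Behrend [7] and Alon, Moitra and Sudakov [1].

Let $A=\{1,\dots,2^h\}^h$. Squared Euclidean norms take at most $h4^h\le8^h$ values on $A$. So some $S\subseteq A$ with $|S|\ge|A|/8^h$ has all its vectors of one norm $\varrho$. Let $U=\{1-2^h,\dots,2^{h+1}\}^h$, which contains $A+S$ and $A-S$.

A *state* is a tuple $z=(z_1,\dots,z_h)\in A^h$. There are $k$ states. For each, define a matching between a left and a right copy of $U^h$:
$$I_z=\{(z+s,\ z-s):s\in S^h\}.$$
These matchings are edge-disjoint, since an edge determines its midpoint. We have
$$|U^h|=3^{h^2}k,\qquad r:=|I_z|\ge8^{-h^2}k.$$

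Each $I_z$ is induced in the union $I=\bigcup_zI_z$. To see this, suppose $(z+s,z-s')\in I$ with $s,s'\in S^h$. Then $\|s_i+s'_i\|=2\varrho$ for every $i$, which forces $s=s'$.

**A code.** Let $L=h^2+3h$. Then $\binom L{\lfloor L/2\rfloor}\ge2^L/(L+1)\ge|A|$. So we can give the elements $c\in A$ distinct words $\chi(c)\in\{+,-\}^L$ that all have the same number of plus signs. It follows that
$$c\ne c'\ \Longrightarrow\ \text{some }j\text{ has }\chi(c)_j=-\text{ and }\chi(c')_j=+. \tag{9}$$

**Pendant leaves.** As in [3, Appendix A], private leaves make a vertex available only at random. To *thin a vertex to* $\alpha\in(0,1)$, attach the least number $j$ of private leaves with $(1-p)^j\le\alpha$.

Call the vertices other than these leaves *core vertices*. A core vertex is *active* if none of its leaf edges survives. Since $p\le1/2$, a thinned vertex is active with probability in $(\alpha/2,\alpha]$, independently of the others.

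Inactive vertices can always be matched to their leaves. So if $K\subseteq G_p$ contains all surviving leaf edges, then
$$\mu(K)=\iota+\mu\big(K[\text{active core vertices}]\big), \tag{10}$$
where $\iota$ is the number of inactive core vertices.

**Random bipartite graphs.** If each edge of $K_{n',n}$, with $n'\le n$, survives independently with probability $p$, then
$$\Pr[\text{no matching covers the side of size }n']\le4n^2e^{-pn/2}. \tag{11}$$
It suffices to treat $n'=n$. By Hall's theorem, failure gives sets of sizes $s$ and $n+1-s$ on opposite sides with no edge between them, where $1\le s\le(n+1)/2$. A union bound gives $2\sum_{s\ge1}(n^2e^{-pn/2})^s$. This proves (11) whenever its right side is below $1$.

### 6.2 The graph

Set
$$b=\lceil k/p^2\rceil,\qquad B=\lceil100\Lambda/p\rceil,\qquad Y=2|U^h|\,h\,|A|\,B,\qquad n=C_0(hLY)^2,$$
where $C_0$ is a large absolute integer.

**Switches.** For each $(i,j)\in[h]\times[L]$, take a copy of $K_{n,n}$ and thin all its vertices to $1/2$. The switch has *sign* $+$ if its active left vertices outnumber its active right vertices by at least $Y$. It has sign $-$ in the symmetric case, and no sign otherwise.

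**Ports.** For each $x\in U^h$, take a group $P_x$ of $b$ left vertices and a group $P'_x$ of $b$ right vertices. Thin these vertices to $1/(4pb)$. Their activity probability $a$ satisfies
$$1/8<abp\le1/4. \tag{12}$$
For every $(x,y)\in I$, join $P_x$ completely to $P'_y$. Let $F_z$ be the set of edges arising from $I_z$, and let $F=\bigcup_zF_z$. Then $|F_z|=rb^2$ and $|F|=krb^2$.

**Guards.** For $x,y\in U^h$, $i\in[h]$ and $c\in A$, add the following groups.

- If $x_i\notin c+S$, add a group $Q(x,i,c)$ of $B$ right vertices. Join it completely to $P_x$, and to the left side of every switch $(i,j)$ with $\chi(c)_j=-$.
- If $y_i\notin c-S$, add a group $Q'(y,i,c)$ of $B$ left vertices. Join it completely to $P'_y$, and to the right side of every switch $(i,j)$ with $\chi(c)_j=+$.

Guards have no leaves, so they are always active. There are at most $Y$ of them. The resulting graph $G$ is simple and bipartite.

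### 6.3 State probabilities and the choice of $h$

Let $\mathcal E_z$ be the event that every switch $(i,j)$ has sign $\chi(z_i)_j$. These events are disjoint, and they depend only on the leaf edges of the switches.

The imbalance of a switch is a difference of two independent, identically distributed binomials with $n$ trials and success probability in $(1/4,1/2]$. It is symmetric, and takes each value with probability $O(n^{-1/2})$. For large $C_0$, a switch therefore has no sign with probability at most $1/(2hL)$. All the events $\mathcal E_z$ have the same probability $\theta\ge2^{-hL-1}$, so
$$k\theta\ge2^{-3h^2-1}.$$

Let $n_0$ be the number of core vertices. They cover all edges, so $\mu(G_p)\le n_0$. We have $n_0\le2hLn+2|U^h|b+Y$ and $Y\le2^{O(h^2)}k\Lambda/p$. Hence there is an absolute constant $C_1>0$ with
$$n_0\le2^{C_1h^2}\Big(\frac{k\Lambda}p\Big)^2,\qquad\frac{k\theta r}{512p}\ge2^{-C_1h^2}\frac kp. \tag{13}$$

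Choose $h$ to be the largest positive integer such that
$$2^{h^3+2C_1h^2}<\frac p{\epsilon\Lambda^2}. \tag{14}$$
If there is none, then $p=O(\epsilon\Lambda^2)$. In that case the bound $\Omega(1/(p\epsilon))$ of [3] is $\Omega(\epsilon^{-2}\Lambda^{-2})$, which already proves Theorem 2. Otherwise, (13) and (14) give
$$n_0\le\epsilon^{-2},\qquad\frac{k\theta r}{512p}>\epsilon n_0. \tag{15}$$

### 6.4 A state isolates its induced matching

Condition on any outcome of the switch leaf edges for which $\mathcal E_z$ holds. Call $P_x$ *open* if $x\in z+S^h$, and call $P'_y$ *open* if $y\in z-S^h$. All other port groups are *closed*. The *smaller* and *larger* sides of a switch refer to its active vertices only.

Let $\Gamma$ consist of:

- the smaller side of every switch;
- all guards in groups $Q(x,i,c)$ or $Q'(y,i,c)$ with $c\ne z_i$;
- all active ports in closed groups.

**Claim 8.** Every edge between active core vertices either meets $\Gamma$ or belongs to $F_z$.

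*Proof.* Edges inside a switch meet its smaller side.

Consider a guard outside $\Gamma$, say in $Q(x,i,z_i)$. This group exists only if $x_i\notin z_i+S$, so $P_x$ is closed. The guard's other neighbors are left vertices of switches of sign $-$. Thus all its active neighbors lie in $\Gamma$. The groups $Q'$ are symmetric.

An edge between active ports that misses $\Gamma$ joins two open groups. It lies in $F_z$ because $I_z$ is induced. $\blacksquare$

**Claim 9.** Except with conditional probability at most $\epsilon^{30}$, the graph $G_p$ has a matching of size $|\Gamma|$ that uses only active core vertices and avoids all open groups.

*Proof.* By (9), each guard group with $c\ne z_i$ is completely joined to the larger side of some switch $(i,j)$. Assign the group to one such switch. In each switch, we try to match the smaller side and the assigned guards into the larger side. There is enough room, because the surplus is at least $Y$.

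For a closed group $P_x$, choose $i$ with $x_i\notin z_i+S$. We try to match the active ports of $P_x$ into $Q(x,i,z_i)$. Closed right groups are treated symmetrically. By (12), a given port group has more than $B$ active vertices with probability at most
$$(e\,ab/B)^B\le e^{-B}\le\epsilon^{40}.$$

If no group does, all these tasks are instances of (11) on disjoint vertex sets. In each of them, the side we match into has at least $B$ vertices. The bound (11) is decreasing in this range, and $B\le n_0\le\epsilon^{-2}$. So each task fails with probability at most $4B^2e^{-pB/2}\le\epsilon^{40}$.

There are at most $2n_0$ failure events in total. If none occurs, every vertex of $\Gamma$ is matched to a vertex outside $\Gamma$, and no open port is used. $\blacksquare$

### 6.5 The loss of a sparse subgraph

Let $H\subseteq G$ satisfy $|H\cap F|\le|F|/4$. We show that $H$ is not an $\epsilon$-sparsifier. We may add to $H$ all edges outside $F$.

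Call an edge of $F_z$ *live* if it survives and both its ends are active. Given $\mathcal E_z$, this has probability $a^2p$. By (10) and Claim 8,
$$\mathbb E[\mu(H\cap G_p)\mid\mathcal E_z]\le\mathbb E[\iota+|\Gamma|\mid\mathcal E_z]+a^2p\,|H\cap F_z|.$$

The graph $F_z$ is a disjoint union of copies of $K_{b,b}$. So a live edge of $F_z$ meets another live edge of $F_z$ with conditional probability at most $2abp\le1/2$. The live edges that meet no other form a matching on open ports. By (10) and Claim 9,
$$\mathbb E[\mu(G_p)\mid\mathcal E_z]\ge\mathbb E[\iota+|\Gamma|\mid\mathcal E_z]+\tfrac12a^2p\,|F_z|-n_0\epsilon^{30}.$$

We always have $\mu(G_p)\ge\mu(H\cap G_p)$. Summing over the disjoint events $\mathcal E_z$, and using (12) and (15), gives
$$\begin{aligned}
\mathbb E\mu(G_p)-\mathbb E\mu(H\cap G_p)
&\ge\theta\Big(a^2p\big(\tfrac12|F|-|H\cap F|\big)-kn_0\epsilon^{30}\Big)\\
&\ge k\theta\Big(\frac r{256p}-\epsilon^{28}\Big)\\
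&\ge\frac{k\theta r}{512p}\ >\ \epsilon n_0\ \ge\ \epsilon\,\mathbb E\mu(G_p).
\end{aligned}$$

Every $\epsilon$-sparsifier therefore contains more than $krb^2/4$ edges of $F$. There are $3^{h^2}kb$ left ports, so its maximum degree is at least
$$\frac{rb}{4\cdot3^{h^2}}\ge2^{-O(h^2)}\Big(\frac kp\Big)^2 .$$
Maximality of $h$ in (14) gives $k/p\ge2^{-O(h^2)}/(\epsilon\Lambda^2)$, while (14) itself gives $h^2=O(\Lambda^{2/3})$. The degree is thus at least $\epsilon^{-2}\exp(-O(\Lambda^{2/3}))$. This proves Theorem 2. $\blacksquare$
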